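\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{case}{Case}

\title{Fano Manifolds without Maximal Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 17$ we construct a rigid smooth Fano variety $X$ of dimension $n$, with $-K_X$ very ample, which has no maximal log Calabi-Yau degeneration. In fact, all strata of all its log Calabi-Yau degenerations have dimension at least $\lfloor n/17\rfloor$. We deduce that the component of the Hilbert scheme containing the anticanonical model of $X$ contains no Stanley-Reisner scheme, and that the Calabi-Yau hyperplane sections of $X$ have no degeneration with maximally unipotent monodromy.
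\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth complex Fano variety. One way to study $X$ is to degenerate it to the Stanley-Reisner scheme of a simplicial complex. Christophersen and Ilten \cite{CI14,CI16} used such degenerations to compare Fano varieties with toric varieties inside a Hilbert scheme. With higher-dimensional Fano varieties in mind, Ilten and Turo \cite{IT} constructed them for varieties built from the dual quotient bundle on $G(2,n)$. Here we ask whether every Fano manifold can be treated in this way.

This is closely tied to a basic question in mirror symmetry. The constructions of Gross and Siebert \cite{GS11,GS19} start from a log Calabi-Yau pair, or a degeneration of such pairs, which is \emph{maximal}: it has a zero-dimensional stratum. The smallest dimension of a stratum among all log Calabi-Yau structures on $X$ itself is the \emph{coregularity} of $X$, see \cite{Mor}. Avilov, Loginov and Przyjalkowski \cite{ALP} showed that it is positive for a general quartic threefold and a general sextic double solid. They also record a suggestion of Gross to build the mirror from an anticanonical divisor on a deformation of $X$. Indeed, the obstruction in their examples disappears once $X$ is allowed to move. A quartic degenerates to four hyperplanes, and every smooth well formed Fano weighted complete intersection has a nef-partition and a toric degeneration \cite{PS}. We show that for Fano manifolds in general, moving $X$ does not help.

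Our examples are the hypersurfaces
\[
X_d=\{y_0z_0^d+\ldots+y_dz_d^d=0\},\qquad d\geq 3,
\]
in certain split $\PP^d\times\PP^d$-bundles over $(\PP^d)^{d+1}$, see \S\ref{sec:X}. They are towers of projective bundles of dimension $d^2+3d-1$, their anticanonical bundles are very ample, and they are rigid (Proposition \ref{prop:rigid}). Throughout the paper we fix $d\geq 3$, $r\geq 1$, $s\geq 0$ and set
\begin{equation}\label{eqn:X}
X=(X_d)^r\times \PP^s,\qquad n=\dim X,\qquad c=r(d-2).
\end{equation}
With $d=3$ we obtain every dimension $n\geq 17$, with $c=\lfloor n/17\rfloor$.

The first main result (Theorem \ref{thm:1}) is that \emph{every stratum of every log Calabi-Yau degeneration of $X$ has dimension at least $c$}. The boundary may have arbitrary rational coefficients, the polarization is arbitrary, and the bound is sharp. Thus $X$ has no maximal degeneration, and the distance from maximality can grow linearly with the dimension.

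The second main result (Theorem \ref{thm:2}) is that \emph{in its anticanonical embedding, $X$ does not degenerate to any Stanley-Reisner scheme}. In pluri-anticanonical embeddings we exclude all triangulated pseudomanifolds, with or without boundary. No $\QQ$-Gorenstein hypothesis is placed on the family.

The third main result (Theorem \ref{thm:3}) is that \emph{the smooth anticanonical divisors of $X$ are Calabi-Yau manifolds with no large complex structure limit}. Calabi-Yau threefolds without maximally unipotent monodromy were found by Rohde \cite{Roh}, and further ones by Garbagnati \cite{Gar} and by Cynk and van Straten \cite{CvS}. Those are resolutions of special quotients and double covers, whereas ours are general hyperplane sections of a Fano manifold.

The key observation is that $X_d$ has a rational contraction onto $\PP^{d-1}$ with a component of multiplicity $d$ over each of $d+1$ general hyperplanes. By the canonical bundle formula, these hyperplanes use up all but $1/d$ of the degree of $-K_{\PP^{d-1}}$, and what remains is too small to create deep strata, even in a family. The principle that coregularity is bounded below by that of the base of a fibration appears in \cite[Proposition 3.28]{Mor}. Estimates of log canonical thresholds for such hyperplane arrangements go back to the study of Brieskorn-Pham orbifolds in \cite{BGK}.

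\section{Preliminaries}
We work over $\CC$. Throughout, $(C,0)$ is a smooth connected pointed curve and $t$ is a local parameter at $0$. We shrink $C$ around $0$ whenever convenient. In particular, we may assume that $C$ is affine, $K_C\sim 0$, and $t$ vanishes only at $0$.

\subsection{Stanley-Reisner schemes}
For a simplicial complex $\K$ on $\{0,\ldots,M\}$, the \emph{Stanley-Reisner scheme} $\PP(\K)\subset\PP^M$ is the reduced union of the coordinate subspaces spanned by the faces of $\K$. These are exactly the subschemes defined by square-free monomial ideals. We call a pure complex \emph{non-branching} if each face of codimension one lies in at most two facets. Triangulated pseudomanifolds are non-branching. Examples are triangulations of polytopes, and the joins of spheres with simplices used in \cite{CI14,IT}.

\subsection{Log Calabi-Yau degenerations}
We use the terminology of \cite{KM}. A \emph{sub-pair} $(Y,B)$ consists of a normal variety and a $\QQ$-divisor, not necessarily effective, with $K_Y+B$ $\QQ$-Cartier. A \emph{divisorial valuation} is a positive rational multiple of $\ord_E$ for a prime divisor $E$ over $Y$. We write $A_{Y,B}(v)$ for its log discrepancy, which is homogeneous in $v$, and set $A_Y=A_{Y,0}$. The sub-pair is \emph{lc} if $A_{Y,B}\geq 0$, and then $v$ is an \emph{lc place} if $A_{Y,B}(v)=0$.

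Suppose that $Y$ is smooth and that $B$ has simple normal crossing (snc) support and coefficients at most one. A \emph{stratum} of $(Y,B)$ is an irreducible component of an intersection of components of $B$ with coefficient one. The lc places are exactly the divisorial valuations which are centered at a stratum and monomial in the components cutting it out, see \cite[\S 5]{JM}.

\begin{defn}\label{defn:degen}
A \emph{log Calabi-Yau degeneration} of $X$ consists of a smooth variety $\Y$ projective over $C$, a birational morphism from its generic fiber to $X_{\CC(C)}$, and a $\QQ$-divisor $B$ on $\Y$ such that:
\begin{enumerate}[(i)]
\item $K_\Y+B\sim_\QQ 0$;
\item the coefficients of $B$ are at most one, and the union of its support with the fiber $\Y_0$ is snc;
\item the pushforward of $B$ to $X_{\CC(C)}$ is effective.
\end{enumerate}
The \emph{strata of the degeneration} are the strata of $(\Y,B)$ contained in $\Y_0$. The degeneration is \emph{maximal} if one of them is a point.
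\end{defn}

We impose no effectivity on the vertical part of $B$. As $X$ is rigid, fixing the generic fiber loses nothing, see Corollary \ref{cor:family}.

\begin{lemma}\label{lemma:weights}
Let $S$ be a stratum of $(Y,B)$, and let $Y\dashrightarrow \Pi$ be a rational map to a projective variety. There is an lc place with center $S$ on $Y$ whose center on $\Pi$ has dimension at most $\dim S$.
\end{lemma}
\begin{proof}
Embed $\Pi$ in a projective space and write the map as $(q_0:\ldots:q_l)$ with $q_j\in\CO_{Y,S}$. Expand the $q_j$ in $\CC(S)[[s_1,\ldots,s_k]]$, where the $s_i$ define the components cutting out $S$. Choose positive integer weights for the $s_i$ which separate the finitely many vertices of the Newton polyhedra of the non-zero $q_j$, and let $v$ be the resulting monomial valuation. Each non-zero $q_j$ has a single leading term, and $v(q_i)=v(q_j)$ only if the leading monomials agree. In that case the residue of $q_i/q_j$ lies in $\CC(S)$. Hence the function field of the center of $v$ on $\Pi$ is contained in $\CC(S)$.
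\end{proof}

We will need the canonical bundle formula in the following form. Let $f\colon W\to T$ be a surjective morphism with connected fibers between normal varieties projective over $C$. Let $(W,B_W)$ be an lc sub-pair with $K_W+B_W\sim_\QQ 0$. For a prime divisor $P$ over $T$, set
\[
\gamma_P=\inf\{A_{W,B_W}(v)\ |\ v\ \textrm{divisorial},\ v|_{\CC(T)}=\ord_P\}\geq 0.
\]
This is the log canonical threshold of the pullback of $P$ over the generic point of $P$. For a projective birational morphism $T'\to T$ with $T'$ normal, set
\[
B_{T'}=\sum_{P\subset T'}(1-\gamma_P)P,\qquad M_{T'}=-K_{T'}-B_{T'},
\]
where canonical divisors are chosen compatibly on all models.

\begin{thm}[{\cite{Kol07}, \cite[Theorem 3.6]{FG}}]\label{thm:cbf}
If $B_W$ is effective on the generic fiber of $f$, then $M_{T'}$ is nef over $C$ for all sufficiently high smooth models $T'$.
\end{thm}

Effectivity on the generic fiber guarantees the rank condition in the definition of an lc-trivial fibration in \cite{FG}.

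\subsection{The varieties $X_d$}\label{sec:X}
Consider $(\PP^d)^{d+1}$ with factors indexed by $i=0,\ldots,d$. Let $x_{i0},\ldots,x_{id}$ be coordinates on the $i$th factor, $H_i$ its hyperplane class, and $H=\sum H_i$. Let $V$ be the fiber product of two split $\PP^d$-bundles over $(\PP^d)^{d+1}$, whose tautological bundles $\CO(\xi)$ and $\CO(\eta)$ have direct images
\[
\bigoplus_{j=0}^d\CO(-H_j)\qquad\textrm{and}\qquad\bigoplus_{j=0}^d\CO(dH_j).
\]
Then $V$ is a smooth toric variety with Cox coordinates $x_{ij},z_i,y_i$ of degrees
\begin{equation}\label{eqn:degrees}
\deg x_{ij}=H_i,\qquad \deg z_i=\xi+H_i,\qquad \deg y_i=\eta-dH_i.
\end{equation}
Each monomial $y_iz_i^d$ has degree $\eta+d\xi$. We define $X_d\subset V$ by $\sum y_iz_i^d=0$.

\begin{prop}\label{prop:fano}
The variety $X_d$ is a tower of projective bundles of dimension $d^2+3d-1$, and $-K_{X_d}$ is very ample.
\end{prop}
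\begin{proof}
The equation is linear in $y$, and its coefficients $z_i^d$ have no common zero. Hence $X_d$ is the projectivization of a rank $d$ vector bundle on the $\PP^d$-bundle with fiber coordinates $z_i$. Summing the degrees \eqref{eqn:degrees} gives $-K_V=2H+(d+1)(\xi+\eta)$, so by adjunction
\[
-K_{X_d}=H+(\xi+H)+d\eta.
\]
The direct images of $\CO(\xi+H)$ and $\CO(\eta)$ on $(\PP^d)^{d+1}$ are globally generated. Thus $H$, $\xi+H$ and $\eta$ are base point free, and together they embed $V$ in a product of three projective spaces. The claim follows.
\end{proof}

\begin{ex}
The variety $X_3$ has dimension $17$ and Picard number $6$. It is a bundle over $(\PP^3)^4$ with fiber $\{\sum y_iz_i^3=0\}\subset\PP^3\times\PP^3$, the fivefold studied by Batyrev and Tschinkel \cite{BT}. For any $d$, the fiber is the projectivization of the pullback of the dual quotient bundle on $\PP^d$ under $z_i\mapsto z_i^d$. Such toric vector bundles are studied in \cite{GM}. The class $\eta+d\xi$ is not nef on $V$, so $X_d$ lies outside the setting of nef-partitions.
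\end{ex}

Let $\Pi_d\cong\PP^{d-1}$ be the hyperplane $p_0+\ldots+p_d=0$ in $\PP^d$. The $d+1$ hyperplanes $\Theta_i=\{p_i=0\}\subset\Pi_d$ are in general position. Set $N=(d+1)^2-1$, and consider the map
\[
\phi\colon X_d\dashrightarrow \Pi_d\times\PP^N,\qquad p_i=y_iz_i^d,\qquad u_{ij}=x_{ij}/z_i.
\]

\begin{lemma}\label{lemma:contraction}
The map $\phi$ restricts to an isomorphism from $\{z_0\cdots z_d\neq 0\}$ onto an open subset whose complement has codimension at least two. The prime divisor $Z_i=\{z_i=0\}\subset X_d$ satisfies
\[
\ord_{Z_i}|_{\CC(\Pi_d)}=d\cdot\ord_{\Theta_i}.
\]
\end{lemma}
\begin{proof}
Where no $z_i$ vanishes, we can use the torus defined by \eqref{eqn:degrees} to set all $z_i=1$. The remaining two-dimensional torus scales all $x_{ij}$ by one factor, and all $y_i$ by an independent factor. The equation becomes $\sum y_i=0$. So the image is the complement of the subsets $\{u_{i0}=\ldots=u_{id}=0\}$, which have codimension $d+1$.

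The divisor $Z_i$ is the preimage of a prime divisor under the projective bundle of Proposition \ref{prop:fano}, so it is reduced and irreducible. No other Cox coordinate vanishes on it identically. It dominates $\Theta_i$, and for $j\neq i$ the function $p_i/p_j$ vanishes along it to order $d$.
\end{proof}

\section{Rigidity Results}
From now on $X$, $n$ and $c$ are as in \eqref{eqn:X}.

\begin{prop}\label{prop:rigid}
We have $H^1(X,T_X)=0$. For every smooth $D\in|-K_X|$ we also have $H^1(D,T_X|_D)=0$.
\end{prop}
\begin{proof}
By the K\"unneth formula, it suffices to prove the first claim for $X_d$. Let $E$ be zero or one of the classes in \eqref{eqn:degrees}. The direct images of $\CO_V(\xi+H_i)$ and $\CO_V(\eta-dH_i)$ on $(\PP^d)^{d+1}$ are
\[
\bigoplus_j\CO(H_i-H_j)\qquad\textrm{and}\qquad\bigoplus_j\CO(dH_j-dH_i),
\]
and the higher direct images vanish. The bundles $\CO_{\PP^d}(-1)$ and $\CO_{\PP^d}(-d)$ have no cohomology, so $H^q(V,\CO(E))=0$ for $q>0$ in all cases. Moreover, $E-\eta-d\xi$ has degree $-1$ or $-d$ on the fibers of one of the two $\PP^d$-bundles, so it has no cohomology at all. Hence $H^q(X_d,\CO(E))=0$ for $q>0$. The toric Euler sequence now gives $H^1(X_d,T_V|_{X_d})=0$.

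By the normal bundle sequence, it remains to see that
\[
H^0(X_d,T_V|_{X_d})\to H^0(X_d,\CO(\eta+d\xi))
\]
is surjective. As $H^1(V,\CO_V)=0$, the target is spanned by monomials $y_iz^\alpha x^\beta$ with $|\alpha|=d$. The degree of $x^\beta$ must be $dH_i-\sum\alpha_jH_j$, which is effective only if $z^\alpha=z_i^d$. So the target is spanned by the monomials $y_iz_i^d$, and these are the images of the vector fields $y_i\frac{\partial}{\partial y_i}$.

For the second claim, note that $H^2(X,T_X(-D))=H^2(X,\Omega_X^{n-1})=0$, since $X$ is a tower of projective bundles and $n\neq 3$. Now use the first claim.
\end{proof}

\begin{cor}\label{cor:trivial}
Consider a flat projective family over a smooth connected curve.
\begin{enumerate}[(i)]
\item If one fiber is isomorphic to $X$, then after a finite base change the generic fiber is the base change of $X$.
\item If one fiber is isomorphic to a smooth $D\in|-K_X|$, then after a finite base change the generic fiber is a smooth anticanonical divisor in the base change of $X$.
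\end{enumerate}
\end{cor}
\begin{proof}
By Proposition \ref{prop:rigid}, the relative scheme of morphisms from the fibers to $X$ is smooth over the curve at the given isomorphism or embedding. Being an isomorphism or a closed embedding is an open condition, and the class of the image divisor is locally constant because $H^1(X,\CO_X)=0$. So the morphisms of the required kind form a scheme dominating the curve.
\end{proof}

\section{A Discrepancy Computation}
Set $\Pi=(\Pi_d)^r$ and $F=(\PP^N)^r\times\PP^s$. Lemma \ref{lemma:contraction} gives a birational map $X\dashrightarrow\Pi\times F$. Let $\Theta_{k,i}\subset\Pi$ be the pullback of $\Theta_i$ from the $k$th factor, and let $\Theta=\sum\Theta_{k,i}$. We use the same symbols for the pullbacks to
\[
T=\Pi\times C.
\]
We write $T_0$ for the fiber over $0$, and $L$ for the class of multidegree $(1,\ldots,1)$.

\begin{thm}\label{thm:1}
Let $(\Y,B)$ be a log Calabi-Yau degeneration of $X$. If $v$ is an lc place of $(\Y,B)$ with $v(t)>0$, then the center of $v$ on $\Pi$ has dimension at least $c$. Consequently, every stratum of the degeneration has dimension at least $c$. In particular, $X$ has no maximal degeneration.
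\end{thm}

We first record what this says about families in the usual sense.

\begin{cor}\label{cor:family}
Let $\X\to C$ be a flat projective family having $X$ as one of its fibers, and let $(\X,\mathcal B)$ be an lc pair with $\mathcal B\geq 0$ and $K_\X+\mathcal B\sim_\QQ 0$. On any log resolution of $(\X,\mathcal B+\X_0)$, all strata of the crepant pullback of $\mathcal B$ lying over $0$ have dimension at least $c$.
\end{cor}
\begin{proof}
Apply the base change of Corollary \ref{cor:trivial} to the log resolution and normalize. Near a point of the new curve above $0$, this gives a finite toroidal cover. A toroidal resolution of the cover, with the crepant pullback of the boundary, satisfies Definition \ref{defn:degen}. It has a stratum of the same dimension above each original stratum, so Theorem \ref{thm:1} applies.
\end{proof}

The proof of Theorem \ref{thm:1} rests on two estimates.

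\begin{lemma}\label{lemma:estimate}
Let $\Gamma$ be an effective $\QQ$-divisor on $T$ of multidegree $(1,\ldots,1)$ whose support does not contain $T_0$. Let $w$ be a divisorial valuation with $w(t)>0$. Then
\begin{equation}\label{eqn:est1}
w(\Gamma)\leq A_T(w)-w(t).
\end{equation}
If $w$ is an lc place of $(T,\Theta+T_0)$, then also
\begin{equation}\label{eqn:est2}
w(\Gamma)\leq\sum_{k=1}^r\max_i\, w(\Theta_{k,i}).
\end{equation}
\end{lemma}
\begin{proof}
The variety $\Pi$ is a product of projective spaces. Under a general one-parameter subgroup of its torus, $\Gamma|_{T_0}$ specializes to a sum of toric divisors with coefficients at most one. By semicontinuity of log canonical thresholds \cite[\S 9.5]{Laz}, the pair $(T_0,\Gamma|_{T_0})$ is lc. Inversion of adjunction \cite[Theorem 5.50]{KM}, applied to $(1-\epsilon)\Gamma$ for all small $\epsilon>0$, gives \eqref{eqn:est1}.

Now let $w$ be an lc place of $(T,\Theta+T_0)$. In each factor of $\Pi$, at most $d-1$ of the numbers $w(\Theta_{k,i})$ are positive. We can therefore choose affine coordinates on that factor which include equations for these hyperplanes, in such a way that $w$ is monomial in $t$ and the chosen coordinates. For suitable $e>0$, the divisor $e\Gamma$ is defined by a polynomial over $\CO_{C,0}$ of degree at most $e$ in each of the $r$ groups of variables. Since $\Gamma$ does not contain $T_0$, some monomial of this polynomial has a unit coefficient. Then $w(e\Gamma)$ is at most the weight of that monomial, which gives \eqref{eqn:est2}.
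\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Set $W=\Pi\times F\times C$, which is birational to $\Y$. Let $B_W$ be the crepant transform of $B$. Then $K_W+B_W\sim_\QQ 0$, and $(W,B_W)$ has the same log discrepancies as $(\Y,B)$. By Lemma \ref{lemma:contraction}, each prime divisor of $W$ dominating $C$ corresponds to a prime divisor of $X_{\CC(C)}$. Its coefficient in $B_W$ is therefore non-negative. In particular, Theorem \ref{thm:cbf} applies to the projection $W\to T$.

We begin by bounding $B_T$ from below. If $P\subset T$ is a prime divisor dominating $C$, the valuation $\ord_{P\times F}$ shows that $\gamma_P\leq 1$. For $P=\Theta_{k,i}$ we instead use the divisor $Z\subset X\times C$ defined by $z_i=0$ in the $k$th factor. Its log discrepancy is at most one, and $\frac1d\ord_Z$ restricts to $\ord_P$ by Lemma \ref{lemma:contraction}. Hence $\gamma_P\leq 1/d$. After shrinking $C$, we can thus write
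\[
B_T=\left(1-\tfrac1d\right)\Theta+(1-\gamma)T_0+G,
\]
where $\gamma=\gamma_{T_0}\geq 0$ and $G$ is effective with no vertical components. Since
\[
d-(d+1)\left(1-\tfrac1d\right)=\tfrac1d,
\]
the divisor $G+M_T$ has multidegree $(\frac1d,\ldots,\frac1d)$.

Now let $v$ be an lc place with $v(t)>0$. Its restriction $w$ to $\CC(T)$ is non-trivial, hence divisorial \cite[Lemma 4.1]{BHJ}. After rescaling, $w=\ord_P$ for a prime divisor $P$ on a smooth projective model $\mu\colon T'\to T$, and $\gamma_P=0$. We take $T'$ so high that $M_{T'}$ is nef over $C$. Let $m_P$ be the coefficient of $P$ in the exceptional divisor $\mu^*M_T-M_{T'}$. Comparing coefficients of $P$ in
\[
K_{T'}+B_{T'}+M_{T'}=\mu^*(K_T+B_T+M_T)
\]
gives $\gamma_P=A_{T,B_T}(w)-m_P$. With $\psi=d\,(w(G)+m_P)$, this reads
\begin{equation}\label{eqn:key}
0=\left(1-\tfrac1d\right)\big(A_T(w)-w(t)-w(\Theta)\big)+\tfrac1d\big(A_T(w)-w(t)-\psi\big)+\gamma\, w(t).
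\end{equation}

Next, we claim that $\psi$ is a limit of numbers $w(\Gamma)$ with $\Gamma$ as in Lemma \ref{lemma:estimate}. As $T$ is smooth, there are $a>0$ and an exceptional divisor $E$ such that $a\mu^*L-E$ is ample over $C$. For rational $\epsilon>0$, the divisor $M_{T'}+\epsilon(a\mu^*L-E)$ is then ample, $C$ being affine. It is thus $\QQ$-linearly equivalent to an effective divisor $R_\epsilon$ whose support contains neither $P$ nor the strict transform of $T_0$. We have
\[
\mu^*\mu_*R_\epsilon-R_\epsilon=\mu^*M_T-M_{T'}+\epsilon E,
\]
because the two sides are exceptional and $\QQ$-linearly equivalent. So $w(\mu_*R_\epsilon)$ tends to $m_P$ as $\epsilon\to 0$. The divisors
\[
\Gamma_\epsilon=\frac{G+\mu_*R_\epsilon}{1/d+\epsilon a}
\]
satisfy the hypotheses of Lemma \ref{lemma:estimate}, and $w(\Gamma_\epsilon)\to\psi$. This proves the claim.

All three summands in \eqref{eqn:key} are now non-negative: the first because $\Theta+T_0$ is snc, and the second by \eqref{eqn:est1}. So all three vanish. The vanishing of the first says that $w$ is an lc place of $(T,\Theta+T_0)$. The vanishing of the first two, together with \eqref{eqn:est2}, gives
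\[
\sum_{k=1}^r\sum_{i=0}^d w(\Theta_{k,i})=A_T(w)-w(t)=\psi\leq\sum_{k=1}^r\max_i\, w(\Theta_{k,i}).
\]
Hence for each $k$, at most one of the numbers $w(\Theta_{k,i})$ is positive. The center of $w$ is the stratum of $(T,\Theta+T_0)$ cut out by the components on which $w$ is positive. It therefore has codimension at most $r$ in $T_0=\Pi$, and dimension at least $r(d-1)-r=c$.

The assertion about strata follows from Lemma \ref{lemma:weights}.
\end{proof}

\begin{rem}
The bound is attained, already by a constant family. On $X_d$, the divisor
\[
\sum_{i,j}\{x_{ij}=0\}+\{z_0=0\}+\{y_0=0\}+\left(1-\tfrac1d\right)\sum_{i=1}^d\{y_i=0\}
\]
has class $-K_{X_d}$. Under $\phi$, this pair is crepant birational to the product of $\big(\Pi_d,\Theta_0+(1-\frac1d)\sum_{i\geq1}\Theta_i\big)$ with $\PP^N$ and its toric boundary. The product is an snc pair whose minimal strata have dimension $d-2$. Taking products, we see that $X$ has coregularity exactly $c$, and that no degeneration improves on this.
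\end{rem}

\section{Stanley-Reisner Degenerations}
Embed $X\subset\PP^M$ in any way such that $\CO_X(1)\cong\CO_X(-mK_X)$ for some $m\geq 1$. We say that $X$ \emph{degenerates} to $X_0\subset\PP^M$ if the two schemes lie on a common irreducible component of the Hilbert scheme.

\begin{thm}\label{thm:2}
If $m=1$, then $X$ does not degenerate to any Stanley-Reisner scheme. For arbitrary $m$, it does not degenerate to the Stanley-Reisner scheme of a non-branching complex.
\end{thm}

In particular, no initial ideal of the anticanonical ideal of $X$ is square-free, in any system of coordinates. We note one more consequence before giving the proof.

\begin{cor}
For no $m$ does $X$ degenerate to a normal toric variety.
\end{cor}
\begin{proof}
Suppose that it does, and let $Q$ be the polytope of the polarized toric variety. Some dilate $kQ$ has a regular unimodular triangulation $\K$ \cite{KKMS}. Ample line bundles on toric varieties have no higher cohomology, so near the toric fiber we may re-embed a family joining the two varieties by $\CO(k)$. Its general fiber is $X$ by Corollary \ref{cor:trivial}. The toric fiber now has $\PP(\K)$ as an initial degeneration \cite[Corollary 8.9]{Stu}. Components of the Hilbert scheme are invariant under projective transformations, so this contradicts Theorem \ref{thm:2} with $mk$ in place of $m$.
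\end{proof}

The total space of a Stanley-Reisner degeneration need not be $\QQ$-Gorenstein. The next lemma lets us work on a resolution instead. Its second case adapts the use of canonical modifications of a family in \cite{KSB} and \cite[Chapter 5]{Kol23}.

\begin{lemma}\label{lemma:extend}
Let $\X\subset\PP^M\times C$ be a flat family with $\X_0=\PP(\K)$, all other fibers being smooth and connected. Let $\rho\colon\X'\to\X$ be a projective resolution which is an isomorphism over $C\setminus\{0\}$, with $\X'_0$ reduced and snc. Assume that $m=1$ or that $\K$ is non-branching. Then $\X$ is normal, and $\rho_*\CO(mK_{\X'})$ is the reflexive sheaf $\CO(mK_\X)$.
\end{lemma}
\begin{proof}
Normality holds because $\X_0$ is a reduced Cartier divisor with smooth complement.

\begin{case} $m=1$.
Stanley-Reisner rings are $F$-pure in every positive characteristic, so $\X_0$ is Du Bois \cite[Theorem 6.1]{Sch09}. A variety containing a Du Bois Cartier divisor with smooth complement has rational singularities \cite[Theorem 5.1]{Sch07}. Hence $\rho_*\omega_{\X'}=\omega_\X$.
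\end{case}

\begin{case} $\K$ is non-branching.
Let $\pi\colon\X^c\to\X$ be the relative canonical model of $\X'$, which exists by \cite{BCHM}. Then $\X^c$ has canonical singularities and $K_{\X^c}$ is $\pi$-ample. Since $(\X',\X_0')$ is lc and $\X'_0$ is pulled back from $\X$, the pair $(\X^c,\X_0^c)$ is lc. Pluricanonical forms on a variety with canonical singularities extend to its resolutions, so it suffices to show that $\pi$ contracts no divisor.

In codimension one, $\X_0$ is smooth or has two transversal branches. At such points $\X$ is smooth or has formal equation $uv=t^k$, so it is canonical. Hence $\pi$ is an isomorphism outside a closed subset $\Sigma\subset\X_0$ of codimension at least two in $\X_0$.

Suppose that $\pi$ contracts a divisor, necessarily a component of $\X_0^c$. The fiber $\X_0^c$ is connected and Cohen-Macaulay, hence connected in codimension one. So some contracted component meets the strict transform of some component $P$ of $\X_0$ in codimension one. Let $S$ be the normalization of this strict transform, and $g\colon S\to P$ the induced map. By adjunction \cite[\S 4.1]{Kol13},
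\[
(K_{\X^c}+\X_0^c)|_S=K_S+\Delta_S,
\]
and a prime divisor $E_0\subset S$ lying over the intersection has coefficient one in $\Delta_S$. As $g(E_0)\subset\Sigma$, the divisor $E_0$ is $g$-exceptional.

The divisor $\Delta=g_*\Delta_S$ is the sum of those coordinate hyperplanes of the projective space $P$ which lie on a second component of $\X_0$. Thus $(P,\Delta)$ is lc. The divisor
\[
E=K_S+\Delta_S-g^*(K_P+\Delta)
\]
is $g$-exceptional and $g$-ample, so $E\leq 0$ by the negativity lemma \cite[Lemma 3.39]{KM}. Its support contains $E_0$, for otherwise $E$ would have non-positive degree on a contracted curve through a general point of $E_0$. The coefficient of $E_0$ in $\Delta_S$ is therefore strictly less than $1-A_{P,\Delta}(\ord_{E_0})\leq 1$. This is a contradiction.
\end{case}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Suppose that $X$ degenerates to $\PP(\K)$, where $m=1$ or $\K$ is non-branching. Joining the two points of the Hilbert scheme by an irreducible curve gives a flat family $\X\subset\PP^M\times C$ with $\X_0=\PP(\K)$. After a finite base change and shrinking, we may assume by Corollary \ref{cor:trivial} that over $C\setminus\{0\}$ the family is the product with fiber $X$, and that $\CO(mK_\X)\otimes\CO(1)$ is trivial there. By semistable reduction \cite[Theorem 7.17]{KM}, we may also assume that there is a resolution $\rho\colon\X'\to\X$ as in Lemma \ref{lemma:extend}.

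Let $\sigma$ be a nowhere vanishing section of $\CO(mK_\X)\otimes\CO(1)$ over $C\setminus\{0\}$. As $\X_0$ is reduced, we can multiply $\sigma$ by a power of $t$ so that it is regular along all components of $\X_0$, and does not vanish along some component $P\cong\PP^n$. By Lemma \ref{lemma:extend}, the divisor $G$ of $\sigma$ on $\X'$ is effective. It is supported on $\X'_0$. For a general hyperplane section $\mathcal H$ of $\X$, set
\[
B'=\X_0'-\tfrac1mG+\tfrac1m\rho^*\mathcal H.
\]
Then $m(K_{\X'}+B')\sim 0$, and by Bertini's theorem $(\X',B')$ is a log Calabi-Yau degeneration of $X$. Pass to a log resolution $\Y\to\X'$ on which the map to $\Pi$ is a morphism, and let $B$ be the crepant pullback of $B'$. Its coefficients lie in $\frac1m\ZZ$ and are at most one.

The strict transform $\widetilde P\subset\Y$ of $P$ has coefficient one in $B$. Set $B_{\widetilde P}=(B-\widetilde P)|_{\widetilde P}$, and let $B_P$ be its pushforward to $P$. By adjunction $K_{\widetilde P}+B_{\widetilde P}\sim_\QQ 0$, so $(\widetilde P,B_{\widetilde P})$ is crepant over $(P,B_P)$. Near the dense torus of $P$, the variety $\X$ is smooth and the pushforward of $B$ is $P+\frac1m\mathcal H$. It follows that
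\[
B_P=\tfrac1m\mathcal H|_P+\sum_{j=0}^nb_j\Lambda_j,\qquad b_j\in\tfrac1m\ZZ,\quad b_j\leq 1,
\]
where the $\Lambda_j$ are the coordinate hyperplanes. Comparing degrees gives
\[
\sum_{j=0}^n(1-b_j)=\tfrac1m.
\]
Hence exactly $n$ of the $b_j$ equal one, and $(P,B_P)$ has a zero-dimensional stratum.

By Lemma \ref{lemma:weights}, there is an lc place of $(P,B_P)$ whose center on $\Pi$ is a point. Its center on $\widetilde P$ is a stratum $S$ of $(\widetilde P,B_{\widetilde P})$, and thus a stratum of $(\Y,B)$ contained in $\Y_0$. The image of $S$ in $\Pi$ is a point. The exceptional divisor of the blowup of $\Y$ along $S$ is then an lc place contradicting Theorem \ref{thm:1}, since $c\geq 1$.
\end{proof}

\section{Calabi-Yau Hyperplane Sections}
A smooth divisor $D\in|-K_X|$ is a hyperplane section of $X$ in its anticanonical embedding. By the Lefschetz theorem it is a simply connected Calabi-Yau manifold of dimension $n-1$, with $H^q(D,\CO_D)=0$ for $0<q<n-1$.

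Given a smooth projective family of $(n-1)$-folds over $C\setminus\{0\}$, let $(H_{\lim},F^\bullet,W_\bullet)$ be the limit mixed Hodge structure on the middle cohomology. Let $\mathsf N$ be the logarithm of the unipotent part of the monodromy around $0$. The monodromy is \emph{maximally unipotent} if $\mathsf N^{n-1}\neq 0$. This condition holds at any large complex structure limit.

\begin{thm}\label{thm:3}
Consider a smooth projective family over $C\setminus\{0\}$, one fiber of which is isomorphic to a smooth anticanonical divisor of $X$. Then
\[
F^{n-1}H_{\lim}\subset W_{2n-2-c}H_{\lim}.
\]
In particular, the monodromy around $0$ is not maximally unipotent.
\end{thm}
\begin{proof}
Both assertions are unaffected by finite base change. By Corollary \ref{cor:trivial}, we may assume that we have a family of anticanonical divisors in $X\times(C\setminus\{0\})$. By semistable reduction \cite[Theorem 7.17]{KM}, we may extend this pair to a smooth variety $\Y$ with a projective morphism $f\colon\Y\to C$ and a horizontal divisor $\D$, such that $\D+\Y_0$ is reduced and snc. Then $\D\to C$ is a semistable model of our family.

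Let $\Omega$ generate the line bundle $f_*\omega_\Y(\D)$ near $0$, and let $G$ be its zero divisor, which is supported on $\Y_0$. With
\[
B=\D+\Y_0-G,
\]
we obtain a log Calabi-Yau degeneration $(\Y,B)$ of $X$. The sheaf $R^1f_*\omega_\Y$ is torsion free \cite{Kol86} of rank $h^1(X,\omega_X)=0$, so it vanishes. Hence the residue $\omega$ of $\Omega$ along $\D$ generates $f_*\omega_\D$ near $0$.

The form $\omega/t$ on $\D$ has simple poles along the components of $\Y_0$ with coefficient one in $B$, and no other poles. If $k$ such components pass through a point of $\D$, then together with $\D$ they cut out a stratum of dimension $n-k$. By Theorem \ref{thm:1}, we have $k\leq n-c$. In other words,
\[
\omega/t\in W_{n-c}\,\Omega^n_\D(\log\D_0).
\]

We now use Steenbrink's description of $H_{\lim}$, see \cite{Ste} and \cite[\S 11.2]{PSt}. The line $F^{n-1}H_{\lim}$ is the fiber of $f_*\omega_{\D/C}$ at $0$, so it is spanned by the class of the relative form $\alpha=\omega/dt$. The class of a relative top form $\alpha$ lies in $W_{n-1+j}H_{\lim}$ whenever $\frac{dt}{t}\wedge\alpha$ lies in $W_{j+1}\Omega^n_\D(\log\D_0)$. Taking $j=n-1-c$ proves the first assertion.

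The top weight quotient $H_{\lim}/W_{2n-3}$ is of type $(n-1,n-1)$, so $F^{n-1}H_{\lim}$ surjects onto it. As $c\geq 1$, this quotient is zero. Since $\mathsf N$ lowers weights by two, we conclude that $\mathsf N^{n-1}H_{\lim}\subset W_{-1}=0$.
\end{proof}

\begin{rem}
We do not claim that $17$ is the smallest dimension in which these phenomena occur. Our argument needs a non-trivial rational contraction, so it says nothing about Fano manifolds of Picard number one. Theorems \ref{thm:1} and \ref{thm:3} hold for all polarizations, but we do not know whether $X$ has a Stanley-Reisner degeneration outside the cases covered by Theorem \ref{thm:2}.
\end{rem}

\end{document}
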